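\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\hyp}{{\rm hyp}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title[Sharp macroscopic volume comparison]{Sharp macroscopic volume comparison in dimension four and at small scales in every dimension}
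\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a metric on a closed hyperbolic $n$-manifold whose volume is less than the hyperbolic volume. Guth conjectured that, for every $r>0$, some ball of radius~$r$ in the universal cover has larger volume than a hyperbolic ball of radius~$r$. We prove this sharp statement for all radii when $n\le4$, and in every dimension for all radii below a constant depending only on~$n$. The proof uses a Monge--Amp\`ere equation to find, in the conformal class of~$g$, a possibly degenerate metric of the same volume as the hyperbolic one which satisfies a sharp isoperimetric inequality.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature is an upper bound on the volume of infinitesimal balls. Indeed, on a closed Riemannian $n$-manifold~$M$,
\begin{equation}\label{eq:scal}
\vol B(x,r)=\omega_nr^n\Big(1-\frac{\scal(x)}{6(n+2)}\,r^2+O(r^3)\Big)
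\end{equation}
uniformly in~$x$, where $\omega_n$ is the volume of the Euclidean unit ball. Schoen~\cite{schoen} conjectured that a hyperbolic metric has the least volume among the metrics with $\scal\ge-n(n-1)$.

To ask the same question at a fixed scale, let $V_{\tilde M}(r)$ be the largest volume of a ball of radius~$r$ in the universal cover of~$(M,g)$, and let $V(r)$ be the volume of a ball of radius~$r$ in~$\Hy^n$. In the language of~\cite{GuthICM}, the inequality $V_{\tilde M}(r)\le V(r)$ says that the \emph{macroscopic scalar curvature} satisfies $\scal_r(g)\ge\scal_r(\hyp)$ everywhere.

\begin{conjecture}[Guth~{\cite[Conjecture~2]{Guth11}}]\label{conj}
Let $(M,\hyp)$ be a closed hyperbolic $n$-manifold. If $\vol(M,g)<\vol(M,\hyp)$, then $V_{\tilde M}(r)>V(r)$ for every $r>0$.
\end{conjecture}

The theorem of Besson, Courtois and Gallot~\cite{BCG} gives the conclusion beyond a radius depending on~$g$. Other results in arbitrary dimension ask for a much smaller volume. Guth~\cite{Guth11} treated $r=1$ when $\vol(M,g)\le\delta_n\vol(M,\hyp)$. After work of Karam~\cite{K15} on surfaces and of Balacheff and Karam~\cite{BK} on negatively curved metrics, Sabourau~\cite{Sab} reached all radii $r\ge1$ when $\vol(M,g)\le\delta_n$. His assumption was relaxed by Alpert~\cite{Alp}, and then by Zhang.

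\begin{theorem}[Zhang~\cite{Zhang}]\label{theo:zhang}
There is $\delta_n>0$ such that, for every metric~$g$ on a closed oriented hyperbolic $n$-manifold with $\vol(M,g)<\delta_n\vol(M,\hyp)$, we have $V_{\tilde M}(r)\ge V(r)$ for every $r\ge1$.
\end{theorem}

At the infinitesimal scale, Schoen's inequality is obtained up to a dimensional factor in the preprint~\cite{OAI}. The sharp Conjecture~\ref{conj} was proved for surfaces by Chodosh and Vikman~\cite{CV}, using uniformization. Our main result is sharp in higher dimension.

\begin{theorem}\label{theo:main}
For every $n\ge3$ there is $r_n\in(0,\infty]$, with $r_3=r_4=\infty$, such that the following holds. Let $(M,\hyp)$ be a closed hyperbolic $n$-manifold and let $g$ be a Riemannian metric on~$M$ with $\vol(M,g)<\vol(M,\hyp)$. Then
\[
V_{\tilde M}(r)>V(r)\qquad\text{for every }r\in(0,r_n).
\]
Equivalently, if $\scal_r(g)\ge\scal_r(\hyp)$ for one $r<r_n$, then $\vol(M,g)\ge\vol(M,\hyp)$.
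\end{theorem}

Thus Conjecture~\ref{conj} is true for $n\le4$. In every dimension the volume threshold is optimal, and $r_n$ depends neither on~$M$ nor on~$g$. We do not settle the conjecture for $n\ge5$ and $r\ge r_n$; see Remark~\ref{rem:open}. Two consequences are recorded in Corollary~\ref{coro}.

\medskip

As in~\cite{CV}, we compare $g$ with a well-chosen conformal metric. In place of constant curvature, we ask this metric to satisfy the hyperbolic isoperimetric inequality. Let $P$ be the isoperimetric profile of~$\Hy^n$, so that $P(V(t))=V'(t)$. For $r>0$, let $P_r$ be the $C^1$ function which equals $P$ on $[0,V(r)]$ and has the form $P_r(U)=A_rU+B_rU^{1-1/n}$ for $U\ge V(r)$.

\begin{theorem}\label{theo:conf}
Let $g$ be any Riemannian metric on a closed hyperbolic $n$-manifold~$M$, with $n\ge3$, and let $r<r_n$. There is a bounded measurable function $\lambda\ge0$ on~$M$ such that $\int_M\lambda^n\,dv_g=\vol(M,\hyp)$ and
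\begin{equation}\label{eq:iso}
\int_{\tilde M}|\nabla f|\,\lambda^{n-1}\,dv_g\ \ge\ P_r\Big(\int_{\{f>1\}}\lambda^n\,dv_g\Big)
\end{equation}
for every compactly supported Lipschitz function $f\ge0$ on~$\tilde M$.
\end{theorem}

The function $\lambda^n$ comes from the Jacobian of maps $F:(M,g)\to(M,\hyp)$ for which $\lambda^{n-1}$ times the orthogonal part of~$dF$ is almost divergence free. We pair this tensor with gradients of convex functions on~$\Hy^n$. This device comes from the transport proof of the Euclidean isoperimetric inequality, which goes back to Gromov~\cite{MS}, and from Serre's inequality for divergence-free positive tensors~\cite{Serre}. The main difficulty is to find convex functions which detect the hyperbolic profile exactly.

\medskip

These functions are constructed in Section~\ref{sec:convex} for $n\le4$ and in Section~\ref{sec:small} in general. Theorem~\ref{theo:conf} is proved in Section~\ref{sec:conf}. In Section~\ref{sec:balls}, we return from the conformal metric to the balls of~$g$ and deduce Theorem~\ref{theo:main}. Throughout, $n\ge3$.

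\section{Convex functions and the hyperbolic profile}\label{sec:convex}

In this section, we introduce the quantity to be estimated, solve a Monge--Amp\`ere equation, and treat dimensions three and four. We begin with elementary properties of $\kappa=V/V'$. Note that $P$ is concave, since $P'(V(t))=(n-1)\coth t$.

\begin{lemma}\label{lem:kappa}
We have $0<\kappa'<\frac1n$. The function $V^{1/n}/\kappa$ increases, while $\kappa'V^{1/n}/\kappa$ and $\kappa'$ decrease. The function $P_r$ is concave and increasing, and
\[
n\omega_n^{1/n}U^{1-1/n}\le P_r(U)\le P(U),\qquad B_r\le n\omega_n^{1/n},\qquad\lim_{r\to0}A_r=0.
\]
\end{lemma}

\begin{proof}
Write $s=\sinh t$, $c=\cosh t$ and $x=\kappa/s$. Then $\kappa'=1-(n-1)cx$ and $sx'=1-ncx$. Since $nc\int_0^t\sinh^{n-1}>s^n$, we have $ncx>1$. Hence $\kappa'<\frac1n$, and $V^{1/n}/\kappa$ increases from $n\omega_n^{1/n}$. For $Q=\kappa'-nx^2$, differentiation gives
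\[
(s^{n-1}Q)'=(n+1)s^{n-2}x(ncx-1),\qquad
\Big(\frac{\kappa'V^{1/n}}{\kappa}\Big)'=-\frac{n-1}n\,\frac{V^{1/n}Q}{\kappa^2}.
\]
Thus $Q>0$, which proves the assertions on~$\kappa$. Those on~$P_r$ follow, because $A_r=(1-n\kappa')/\kappa$ and $B_r=n\kappa'V^{1/n}/\kappa$, evaluated at~$r$, and because the derivative of $P(U)/U$ with respect to $U^{-1/n}$ is $B_t$ at $U=V(t)$.
\end{proof}

We write $|E|$ for the volume of $E\subseteq\Hy^n$. For a convex function~$\psi$, set
\[
T=\nabla\psi,\qquad w=|T|,\qquad A=\nabla^2\psi,\qquad\MM(t)=\int_{\{w<t\}}\det A,
\]
where $A$ is the Alexandrov Hessian, defined almost everywhere. We call $\psi$ \emph{regular} if it is smooth on~$\Hy^n$, $A>0$, and $w\to\infty$ at infinity. Elementary symmetric functions are denoted by~$\sigma_k$.

\begin{definition}
For a compact set $E\subseteq\Hy^n$, let $\PP(E)$ be the supremum of $\int_En(\det A)^{1/n}$ over all smooth convex $1$-Lipschitz functions on~$\Hy^n$.
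\end{definition}

A convex $1$-Lipschitz function~$\psi$ on a closed ball~$B$ extends to $\bar\psi=\min_{z\in B}(\psi(z)+d(z,\cdot))$, which has the same properties. Averaging over isometries close to the identity gives smooth approximations whose Hessians converge almost everywhere. By Fatou's lemma, such functions may also be used to bound $\PP(E)$ from below when $E\subseteq B$.

Given $a>0$, we set
\[
\mu=\sqrt{w^2+a^2},\qquad h=\sqrt{1+a^2},\qquad b=n\mu-(n-1)h.
\]
The model function $\psi_*=a\cosh d(o,\cdot)$ has Hessian~$\mu I$. Its gradient has norm less than~$1$ on the ball~$B_*$ of radius~$R$, where $\coth R=h$. We have $\int_{B_*}b=P(|B_*|)-P'(|B_*|)\,|B_*|$. Since $P$ is concave, every $\psi$ with $\det A=\mu^n$ on~$E$ satisfies
\begin{equation}\label{eq:tangent}
\int_En(\det A)^{1/n}-P(|E|)\ \ge\ \int_Eb-\int_{B_*}b.
\end{equation}
Integrals over~$B_*$ always refer to the model.

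\begin{proposition}\label{prop:MA}
Let $E$ be a compact set of positive volume in the interior of a closed ball~$B$, and let $c>0$. Let $G(z,w,a)$ be continuous on $B\times[0,1]\times(0,\infty)$, with $0\le G\le\mu$, and $G\ge ca$ for $z\in E$. There are a number $a>0$, bounded above in terms of $B,E,c$, and a convex $1$-Lipschitz function~$\psi$ on~$B$ with the following properties.
\begin{enumerate}
\item Almost everywhere $\det A=G^n$, and $w<1$ where $G>0$.
\item There are regular functions $\psi_i$ with $(w_i,A_i)\to(w,A)$ almost everywhere on~$B$, such that $\{w_i<1\}$ eventually lies in any given neighborhood of~$B$, and
\[
\int_{\{w_i<t\}}f(w_i)\det A_i\longrightarrow\int_{\{w<t\}}f(w)\det A
\]
for every $t<1$ and every continuous function~$f$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Perron's method with a vanishing discount. For $\varepsilon>0$, consider the convex $1$-Lipschitz functions on~$B$ satisfying $(\det A)^{1/n}\ge G(z,w,e^{\varepsilon\psi})$ almost everywhere. This condition is equivalent to the inequality of measures $\tr(S\nabla^2\psi)\ge nG$ for all continuous $S>0$ with $\det S=1$, so it passes to uniform limits. For a small $a_0>0$ depending on~$B$, the class contains $a_0\cosh d(o,\cdot)+\text{const}$, normalized by $\max e^{\varepsilon\psi}=a_0$. Every member satisfies $nc\,|E|\min e^{\varepsilon\psi}\le\int_B\tr A\le\operatorname{area}(\partial B)$. Hence some member $\psi^\varepsilon$ maximizes $\int_B\psi$. It has the following property:
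\begin{itemize}
\item[(S)] if a smooth function $\varphi$ touches it from below at a point of~$B$, possibly on~$\partial B$, where $|\nabla\varphi|<1$ and $\nabla^2\varphi>0$, then $\det\nabla^2\varphi\le G^n$ at this point.
\end{itemize}
Otherwise, on a ball of small radius~$\eta$ around this point~$z$, we could replace $\psi^\varepsilon$ by $\max\{\psi^\varepsilon,\varphi+\delta(\eta^2/2-d(z,\cdot)^2)\}$ and increase the integral. Along a subsequence, $e^{\varepsilon\psi^\varepsilon}$ tends to a constant $a\ge a_0$ and $\psi^\varepsilon-\min\psi^\varepsilon$ tends uniformly to a function~$\psi$. It satisfies $\det A\ge G^n$ and, by stability of viscosity supersolutions, property~(S). Since $\det A=0$ almost everywhere on each level set of~$w$, this gives~(1).

Obtain $\psi_i$ by smoothing $\bar\psi+i\,d(\cdot,B)$ and adding a very small multiple of $\cosh d(o,\cdot)$. Only the convergence of the integrals needs proof. Let $Z_i(z')$ minimize $\psi_i+\frac12d(\cdot,z')^2$, and let $Z(z')$ minimize $\psi+\frac12d(\cdot,z')^2$ on~$B$. These proximal maps are $1$-Lipschitz and $Z_i\to Z$. The map $z'\mapsto(Z_i,\exp_{Z_i}^{-1}z')$ parametrizes the graph of~$\nabla\psi_i$, and $\det A_i\,dz$ is the restriction to this graph of a fixed $n$-form~$\Omega_n$ on~$T\Hy^n$. By weak continuity of minors, the integrals converge to the integral of $f\,\Omega_n$ over the part $\{w<t\}$ of the Lipschitz manifold~$\Lambda$ parametrized by $(Z,\exp_Z^{-1}z')$.

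Almost every tangent plane of~$\Lambda$ is the graph of a symmetric operator with eigenvalues in $[0,\infty]$, by convexity. We claim that, where $w<1$, if no eigenvalue vanishes then all are finite. Let $u(z')$ be the minimum defining~$Z$. The function $u$ is $C^{1,1}$, and the time-one geodesic flow maps $\Lambda$ onto the graph of~$\nabla u$. At a point~$z_0'$ where $\nabla u$ is differentiable, touch $u$ from below by a smooth function $u_\delta$ with Hessian $\nabla^2u-\delta I$. Then $u_\delta-\frac12d(Z(z_0'),\cdot)^2$ has a nondegenerate local maximum at~$z_0'$. So the local maximum $\varphi_\delta(z)$ of $u_\delta-\frac12d(z,\cdot)^2$ is a smooth function of~$z$, and it touches $\psi$ from below at~$Z(z_0')$. As $\delta\downarrow0$, its Hessian increases to the given operator. Property~(S) proves the claim.

Thus $\Omega_n$ vanishes almost everywhere on the part of $\Lambda\cap\{w<1\}$ where $\det dZ=0$. The area formula for~$Z$ concludes the proof.
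\end{proof}

In all applications, $\chi:B\to[0,1]$ is a continuous function equal to~$1$ on~$E$ such that $\{\chi>0\}\setminus E$ has arbitrarily small volume. As $a$ is bounded independently of~$\chi$, the contribution of this set to our integrals is arbitrarily small.

\begin{theorem}\label{theo:four}
If $n\in\{3,4\}$, then $\PP(E)\ge P(|E|)$ for every compact set~$E$.
\end{theorem}

\begin{proof}
We use a Thom form of~$T\Hy^n$ fitted to the model; compare~\cite{MQ}. In a local orthonormal frame, let $\theta^j$ be the coframe, $\eta^j$ the covariant differential of the tautological vector~$T$, and $\alpha=\sum T^j\theta^j$. Define $n$-forms by
\[
\Omega(\zeta)=\bigwedge_j(\eta^j+\zeta\theta^j)=\sum_k\zeta^{n-k}\Omega_k.
\]
The pullback of $\Omega_k$ by~$\nabla\psi$ is $\sigma_k(A)\,dz$. In curvature~$-1$, the exterior covariant derivative of $\eta^j$ is $\alpha\wedge\theta^j$, so $d\Omega(\zeta)=\alpha\wedge\partial_\zeta\Omega(\zeta)$. Also $(w\,dw+\zeta\alpha)\wedge\Omega(\zeta)=0$. Therefore
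\[
d\Omega_k=-(n-k+1)\,w\,dw\wedge\Omega_{k-2},\qquad dw\wedge\Omega_n=0.
\]
It follows that $\Xi=\sum_{k\equiv n\,(2)}g_k(w)\Omega_k$ is closed if $g_{k-2}'=(n-k+1)wg_k$. We take
\begin{align*}
n=3:&\quad g_3=\frac h{\mu^3},\quad g_1=1-\frac h\mu;\\
n=4:&\quad g_4=\frac{3h^2-\mu^2}{2\mu^5},\quad g_2=\frac{\mu^2-h^2}{2\mu^3},\quad g_0=\frac{3(h-\mu)^2}{2\mu}.
\end{align*}
The form $\Xi$ is closed and restricts to zero on $\{w=1\}$. The polynomial $p(x)=\sum\binom nkg_kx^k$ satisfies $p(\mu)=b$.

Join the gradient of a regular function linearly to~$\nabla\psi_*$ and retract radially onto $\{w\le1\}$. Stokes' theorem on a large ball gives
\begin{equation}\label{eq:degree}
\int_{\{w<1\}}\sum_kg_k\,\sigma_k(A)=\int_{B_*}b.
\end{equation}
The same identity holds on $\{w<t\}$, with $\sqrt{t^2+a^2}$ in place of~$h$. Apply it to the functions~$\psi_i$ of Proposition~\ref{prop:MA}. The terms with $k=n$ and $k=0$ converge. As $g_{n-2}\le0$, Fatou's lemma and Maclaurin's inequality bound the remaining term from above. Letting $i\to\infty$ and then $t\to1$, we obtain
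\[
\int_{\{w<1\}}p(G)\ \ge\ \int_{B_*}b.
\]

It remains to choose $G$ so that $p(G)\le0$ away from~$E$. For $n=3$, put $x_0=0$. For $n=4$, put $x_0=\sqrt{-3g_2/g_4}\le\mu$. Then
\[
p(x_0)=\frac{3(h-\mu)^2}{2\mu}\Big(1-\frac{3(h+\mu)^2}{3h^2-\mu^2}\Big)\le0.
\]
With $G=\chi\mu+(1-\chi)x_0$, we get $\int_Eb\ge\int_{B_*}b$ up to an arbitrarily small error. Now apply~\eqref{eq:tangent}.
\end{proof}

\section{Sets of small volume in every dimension}\label{sec:small}

The goal of this section is the following substitute for Theorem~\ref{theo:four}. Constants $c,C$, and those implicit in~$\lesssim$, are positive and depend only on~$n$.

\begin{theorem}\label{theo:small}
There is $r_n>0$ such that $\PP(E)\ge P_r(|E|)$ for every compact set $E\subseteq\Hy^n$ and every $r<r_n$.
\end{theorem}

We need a sharp estimate for small sets and a rough one for large sets. Both use the Newton tensors of a regular function, defined by $S_{-1}=0$ and $S_k=\sigma_k(A)I-AS_{k-1}$. They satisfy
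\begin{equation}\label{eq:newton}
0\le S_k\le\sigma_kI,\qquad\tr S_k=(n-k)\sigma_k,\qquad\dv S_k=(n-k)S_{k-1}T,
\end{equation}
the last by the Ricci identity. Hence $w^{-n}S_{n-1}T$ has divergence $w^{-n}\langle S_{n-2}T,T\rangle\ge0$. The positivity of this divergence is also exploited in~\cite{ABP}. If $q(t)$ is the flux of this field through $\{w=t\}$, then $q(0)=n\omega_n$ and
\begin{equation}\label{eq:q}
\MM(t)=\int_0^tq(s)s^{n-1}ds,\qquad\int_{\{w<t\}}\langle S_{n-2}T,T\rangle=\int_0^tq'(s)s^n\,ds.
\end{equation}

A second relation between $q$ and~$q'$ will come from the Gauss--Bonnet formula at infinity. Let $N=2k$, and let $\Gamma\subseteq\R^N$ be the convex cone $\{\sigma_1>0,\dots,\sigma_k>0\}$. Recall that the integral of $\sigma_k$ of the Schouten tensor is constant on the conformal class of the round sphere~$S^N$; see~\cite{Via}.

\begin{lemma}\label{lem:morse}
Let $\hat g$ be a smooth conformal metric on~$S^N$. The integral of $\sigma_k$ of its Schouten tensor, taken only over the points where the eigenvalues lie in~$\Gamma$, is at least the value of this integral for the round metric.
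\end{lemma}

\begin{proof}
Write $\hat g=v_0^{-2}g_{S^N}$. Call a smooth function $v>0$ admissible if the Schouten tensor of $v^{-2}g_{S^N}$ has its eigenvalues in~$\bar\Gamma$, that is, if
\[
\nabla^2v+\frac{v^2-|\nabla v|^2}{2v}\,I\in\bar\Gamma.
\]
Admissible functions form a rotation-invariant convex cone containing the positive constants. Averaging a maximum of finitely many of them over rotations gives admissible approximations of this maximum.

Let $v$ be the supremum of the admissible functions below~$v_0$. As in the regularity argument of Bedford and Taylor~\cite{BT}, the inequalities
\[
v\circ e^K\le(1+C'|K|)\,v,\qquad v\circ e^K+v\circ e^{-K}\le(2+C'|K|^2)\,v,
\]
for small Killing fields~$K$, pass from $v_0$ to~$v$. Thus $v$ is Lipschitz and semiconcave. By Dini's theorem it is a uniform limit of admissible functions, so $\Delta v\ge-Nv/2$. Hence $v$ is~$C^{1,1}$, and it satisfies the cone condition almost everywhere. On $\{v<v_0\}$ the eigenvalues lie in~$\partial\Gamma$ almost everywhere, since otherwise we could raise $v$ locally, as in the proof of~(S). On $\{v=v_0\}$, the $2$-jets of $v$ and~$v_0$ agree almost everywhere. It remains to apply the conformal invariance to~$v$, which is legitimate by approximation.
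\end{proof}

For $\varrho\in[0,\infty)^N$, put $s_j=(1-\varrho_j)/(1+\varrho_j)$ and
\[
\Phi(\varrho)=\binom Nk^{-1}\sigma_k(s)\prod_j(1+\varrho_j).
\]
Let $\Phi_+=\Phi$ where $s\in\Gamma$, and $\Phi_+=0$ elsewhere. The polynomial $\Phi$ is symmetric, affine in each variable, and equal to $(1-x^2)^k$ at $(x,\dots,x)$. So $\Phi=\sum_jc_j\sigma_{2j}(\varrho)$, with $c_0=1$ and $c_1=-\frac1{N-1}$. Moreover,
\begin{equation}\label{eq:coercive}
\Phi_+(\varrho)\le\max\{0,\,1-c\,\sigma_2(\varrho)\}.
\end{equation}
Indeed, the region $\{s\in\Gamma\}$ is stable under decreasing any~$\varrho_j$. On it, all second partial derivatives of $\log\Phi$ are nonpositive, by Newton's inequality $\sigma_k\sigma_{k-2}\le\sigma_{k-1}^2$. Since $d\Phi(0)=0$, the function $\Phi$ is nonincreasing there in each variable. Setting all but the two largest variables to zero gives~\eqref{eq:coercive}.

From now on, choose $\ell\in\{1,2\}$ so that $N=n+\ell-1$ is even.

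\begin{lemma}\label{lem:GB}
Let $\psi$ be regular and $t>0$. On $\{w<t\}$, let $\varrho$ consist of the eigenvalues of $tA^{-1}(I-t^{-2}T\otimes T)$ and $\ell-1$ zeros. Then
\[
\int_{\{w<t\}}\Phi_+(\varrho)\,(t^2-w^2)^{\frac\ell2-1}\det A\ \ge\ n\omega_n\int_0^t(t^2-s^2)^{\frac\ell2-1}s^{n-1}ds,
\]
with equality if $\Phi_+(\varrho)=\Phi(\varrho)$ throughout.
\end{lemma}

\begin{proof}
We use Epstein's correspondence between hypersurfaces and conformal metrics; see~\cite{EGM}. Embed $\Hy^n$ totally geodesically in~$\Hy^{N+1}$. The unit vectors $\nu=(T/t,\zeta)$, with $\zeta\in\R^\ell$ normal to~$\Hy^n$, form a closed connected $N$-manifold~$Z$. The covariant differential $\nabla\nu:TZ\to\nu^\perp$ is invertible. The Jacobi fields normal to the geodesics directed by~$\nu$ satisfy $J(0)=\varrho J'(0)$, where $\varrho$ is the quadratic form $tA^{-1}\oplus0$ restricted to~$\nu^\perp$. It has the stated eigenvalues.

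As $\varrho\ge0$, the endpoint map $Z\to S^N$ is a local diffeomorphism, hence a diffeomorphism. For large~$u$, the hypersurface $\exp((u-\psi/t)\nu)$ is orthogonal to these geodesics. Its principal curvatures are $1+2s_je^{-2(u-\psi/t)}+O(e^{-4u})$. Its metric, multiplied by~$4e^{-2u}$, converges smoothly to the conformal metric $\hat g=e^{-2\psi/t}|(1+\varrho)\nabla\nu|^2$ on~$S^N$. By the Gauss equation, the Schouten tensor of~$\hat g$ has eigenvalues $\frac12e^{2\psi/t}s_j$.

Lemma~\ref{lem:morse} therefore says that the integral of $\Phi_+(\varrho)$ over~$Z$, for the metric $|\nabla\nu|^2$, is at least $\vol S^N$. The volume of this metric projects to $\vol(S^{\ell-1})(1-w^2/t^2)^{\ell/2-1}\det(A/t)\,dz$. Computing $\vol S^N$ by the same projection to~$\R^n$ gives the result.
\end{proof}

\begin{proposition}\label{prop:small}
There is $a_n$ with the following property. Let $\psi$ be a function produced by Proposition~\ref{prop:MA}, and let $a\ge a_n$ be any number such that $\det A\le\mu^n$ almost everywhere. Then, for $\beta=1$ and for $\beta=a^{n-1}b/\mu^n$,
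\[
\int_{\{w<1\}}\beta\det A\ \ge\ \int_{B_*}\beta\,\mu^n.\]
\end{proposition}

\begin{proof}
By continuity in~$a$, we may assume $\det A<\mu^n$.

\emph{Step 1: a pointwise inequality.} Fix $T$ with $w<t\le1$. For $A>0$, put $X=\langle S_{n-2}T,T\rangle/\det A$. We claim that there are polynomials $\mathsf a,\mathsf b$ in $t^2/\mu^2$ and $w^2/\mu^2$, with constant terms $1$ and~$\frac1{N-1}$, such that for large~$a$
\begin{equation}\label{eq:pointwise}
\Phi_+(\varrho)\le\mathsf a+\mathsf bX\qquad\text{whenever }\det A\le\mu^n,
\end{equation}
with equality at $A=\mu I$.

Write $Y=\mu A^{-1}$, $\varepsilon=t/\mu$ and $x=w/t$. In an orthonormal basis whose first vector is parallel to~$T$, let $\nu_j(Y)$ be the sum of the principal $j$-minors containing the first index. Then
\[
\sigma_j(\varrho)=\varepsilon^j\big(\sigma_j(Y)-x^2\nu_j(Y)\big),\qquad X=\varepsilon^2x^2\nu_2(Y).
\]
At $Y=I$ and along $\{\det Y=1\}$, we have $d\sigma_j=0$ and $d\nu_j=\binom{n-2}{j-1}dY_{11}$. So $I$ is a critical point of $H=\Phi_+-\mathsf bX$ on this hypersurface if
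\[
\mathsf b=-\frac1{n-2}\sum_{j\ge1}c_j\binom{n-2}{2j-1}\varepsilon^{2j-2}.
\]
Set $\mathsf a=H(I)$. By~\eqref{eq:coercive}, $H\le1-c\min\{1,\varepsilon^2\sigma_2(Y)\}$, whereas $H(I)\ge1-C\varepsilon^2$. Thus it suffices to consider a fixed set $\{Y>0:\det Y\ge1,\ \sigma_2(Y)\le C\}$, which is compact because $n\ge3$. On it, $\varepsilon^{-2}(H-1)$ tends to $-\sigma_2(Y)/(N-1)$ in~$C^2$, uniformly in $x\in[0,1]$. This limit has its only maximum at~$I$. The maximum is nondegenerate along $\{\det Y=1\}$, and the radial derivative there is negative. Hence $I$ maximizes $H$ for small~$\varepsilon$.

\emph{Step 2: an integral inequality.} Let $\Delta_i=q_i-q_*$, where $q_i$ and $q_*$ are the fluxes for $\psi_i$ and~$\psi_*$. Insert~\eqref{eq:pointwise} in Lemma~\ref{lem:GB}, use~\eqref{eq:q}, and subtract the equality given by the model. With $W_i=\{\det A_i>\mu(w_i)^n\}$, we get
\[
\int_0^t(\mathsf a\Delta_i+\mathsf b\,s\Delta_i')(t^2-s^2)^{\frac\ell2-1}s^{n-1}ds\ \ge\ -\int_{W_i\cap\{w_i<t\}}(t^2-w_i^2)^{\frac\ell2-1}\det A_i.
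\]
If $\ell=1$, integrate this over $t\in(0,t_1)$ against $\frac2\pi t(t_1^2-t^2)^{-1/2}dt$ and rename $t_1$ as~$t$. This removes the singular factor and replaces $\mathsf a,\mathsf b$ by averages. In both cases, they are now smooth functions of $(t^2/a^2,s^2/a^2)$ with values $1$ and $\frac1{N-1}$ at the origin.

For $t<1$, the integral of $\det A_i$ over $W_i\cap\{w_i<t\}$ tends to zero, by Proposition~\ref{prop:MA}(2) and Fatou's lemma on the complement of~$W_i$. The nondecreasing functions $q_i$ converge almost everywhere on $(0,1)$ to the function $q$ with $\MM'=q\,t^{n-1}$. Integrating by parts and passing to the limit, we find for $\Delta=q-q_*$ and almost every~$t$
\[
\mathsf b(t,t)\,t^n\Delta(t)\ \ge\ \int_0^t(n\mathsf b+s\,\partial_s\mathsf b-\mathsf a)\,\Delta\,s^{n-1}ds.
\]

\emph{Step 3: conclusion.} Let $D(t)=\int_0^t\beta\Delta s^{n-1}ds$. We must show that $D(1)\ge0$. Since $\beta=1+O(a^{-2})$, $\beta'(s)=O(s/a^2)$ and $n-(N-1)=2-\ell$, a further integration by parts gives
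\[
tD'(t)\ge(2-\ell)D(t)-Ca^{-2}t^2\sup_{[0,t]}|D|.
\]
So $y=t^{\ell-2}D$ satisfies $y(0)=0$ and $y'\ge-\frac12\sup|y|$ when $a$ is large. Unless $y\equiv0$, the maximum of $|y|$ is therefore attained where $y>0$, and then $y(1)\ge\frac12\sup|y|$.
\end{proof}

We now turn to large sets. The next lemma is a functional counterpart of the linear inequalities between quermassintegrals of Gallego and Solanes~\cite{GS}.

\begin{lemma}\label{lem:hardy}
Every regular function satisfies $t^2\int_{\{w<t/2\}}\sigma_{n-2}(A)\lesssim\MM(t)$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by~$\psi/t$, assume $t=1$, and write $\MM=\MM(1)$. Let $f_j=(1-w^2)^j$ on $\{w<1\}$ and $f_j=0$ elsewhere. Set
\[
I_k^j=\int f_j\,\sigma_k(A),\qquad J_k^j=\int f_j\langle S_kT,T\rangle.
\]
Let $u$ be the gradient of a Busemann function, so that $\nabla u=\Pi:=I-u\otimes u$. Integrating $\dv(f_jS_kT)$ and $\dv(f_jS_ku)$ and using~\eqref{eq:newton}, we obtain for $0\le i<j$ and $k\le n-2$
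\begin{gather}
J_{k-1}^j\lesssim I_{k+1}^{j-1},\qquad J_{n-2}^1\lesssim\MM,\label{eq:H1}\\
I_k^j\le2j\int f_{j-1}\langle AS_ku,T\rangle+C\big(J_{k-1}^{j-i}I_{k-1}^{j+i}\big)^{1/2}.\label{eq:H2}
\end{gather}
Only exponents bounded in terms of~$n$ will be used. The integral in~\eqref{eq:H2} is at most $I_{k+1}^{j-1}$. Taking $i=k$ gives
\[
I_k^{j+k+1}\lesssim I_{k+1}^j+\big(I_{k+1}^jI_{k-1}^{j+2k+1}\big)^{1/2}.
\]
By induction on~$k$, it follows that
\begin{equation}\label{eq:H3}
I_k^{j+k+1}\lesssim I_{k+1}^j.
\end{equation}
We want to bound $I:=I_{n-2}^{2n}$. This takes two more integrations by parts.

First, let $L$ be the shape operator of a level set~$\Sigma$ of~$\psi$, and let $u'$ be the tangential part of~$u$. By Codazzi's equation,
\[
\sigma_{n-3}(L)\le\dv_\Sigma\big(S_{n-3}(L)u'\big)+(n-2)\sigma_{n-2}(L).
\]
We also have the algebraic identities
\[
\langle S_kT,T\rangle=w^{k+2}\sigma_k(L),\qquad\langle S_{k+1}T,u'\rangle=-w^{k+1}\langle\nabla w,S_k(L)u'\rangle.
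\]
Multiply the inequality by $f_{n+2}w^{n-2}$, integrate by parts on~$\Sigma$, and use the coarea formula. Since $S_{n-2}\le\sigma_{n-2}I$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:H4}
J_{n-3}^{n+2}\lesssim\int f_{n+1}\big(\langle S_{n-2}T,T\rangle\,\sigma_{n-2}\big)^{1/2}\lesssim(\MM I)^{1/2}.
\end{equation}

Second, write $S=S_{n-1}$ and $W=f_{2n-1}(2-\langle u,T\rangle)u$. As $SA=(\det A)I$,
\begin{align*}
\langle AS_{n-2}u,T\rangle&=\langle u,T\rangle\tr(S\Pi)-\langle Su,\Pi T\rangle,\\
\tr(S\nabla W)&=f_{2n-1}\big[(2-\langle u,T\rangle)\tr(S\Pi)-\langle Su,\Pi T\rangle\big]+O(f_0\det A).
\end{align*}
Since $\int\tr(S\nabla W)=-\int\langle S_{n-2}T,W\rangle$, we deduce
\[
\int f_{2n-1}\langle AS_{n-2}u,T\rangle\le C\MM+C(\MM I)^{1/2}.
\]
Now use~\eqref{eq:H2} with $k=i=n-2$ and $j=2n$, together with \eqref{eq:H3} and~\eqref{eq:H4}. This gives $I\lesssim\MM+(\MM I)^{1/2}+\MM^{1/4}I^{3/4}$, hence $I\lesssim\MM$.
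\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:small}]
Assume $|E|>0$. We apply Proposition~\ref{prop:MA} three times. By approximation, its solutions satisfy Lemma~\ref{lem:hardy} for $t\le1$, and $\MM(1)\ge\omega_n$ by~\eqref{eq:q}.

First take $G=\chi\mu$. Then $\omega_n\le h^n\int\chi$, so there is $U_0>0$, depending only on~$n$, such that $|E|\le U_0$ forces $a\ge a_n$. Proposition~\ref{prop:small} gives $\int\chi^nb\ge\int_{B_*}b$. By~\eqref{eq:tangent}, $\PP(E)\ge P(|E|)\ge P_r(|E|)$. From now on, assume $|E|\ge U_0$.

Next take $G=\chi a$. Fix $a_1\ge a_n$ with $a_1^nU_0\ge2\omega_n$. If $a\ge a_1$, then $\MM(1)\ge2\omega_n$. Otherwise, Proposition~\ref{prop:small} with parameter~$a_1$ and $\beta=1$ gives $\MM(1)\ge(1+c)\omega_n$, because $q_*$ is strictly increasing. As $\MM(1)=a^n\int\chi^n$ and $\PP(E)\ge na|E|$, we obtain
\begin{equation}\label{eq:strict}
\PP(E)\ge(1+c)\,n\omega_n^{1/n}|E|^{1-1/n}.
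\end{equation}

Finally take $G=\delta\chi\mu$, with $\delta>0$ small in terms of~$n$. We claim that
\begin{equation}\label{eq:cheeger}
\PP(E)\ge c|E|.
\end{equation}
This is clear if $a\ge1$. Otherwise, note that $\sigma_{n-2}(A)\ge(\delta\mu)^{-2}\det A$. For $a\le t\le1$, Lemma~\ref{lem:hardy} then gives $\MM(t/2)\le C\delta^2\MM(t)\le2^{-n-1}\MM(t)$. Summing over dyadic values of~$t$, we get
\[
\delta^n|E|\le\int_0^1\mu^{-n}d\MM\lesssim\MM(1)\lesssim\int\chi\mu,
\]
which implies~\eqref{eq:cheeger}.

A convex combination of \eqref{eq:strict} and~\eqref{eq:cheeger} yields $\PP(E)\ge n\omega_n^{1/n}|E|^{1-1/n}+c|E|$. By Lemma~\ref{lem:kappa}, this is at least $P_r(|E|)$ when $r$ is so small that $V(r)\le U_0$ and $A_r\le c$.
\end{proof}

By Theorem~\ref{theo:four}, we may and do take $r_3=r_4=\infty$.

\section{Conformal metrics with hyperbolic isoperimetry}\label{sec:conf}

In this section, we prove Theorem~\ref{theo:conf}. All maps go from $(M,g)$ to $(M,\hyp)$ and are homotopic to the identity. Constants may depend on both metrics.

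We first select one preimage of almost every point. Fix nested partitions of~$M$ into cells with piecewise smooth boundary, each cell being cut in two at the next stage, with diameters tending to zero. Let $F\in W^{1,2n}$. It maps null sets to null sets, so almost every~$z$ avoids the images of all cell boundaries. The degree of~$F$ at~$z$ is odd, and if it is odd on a cell then it is odd on exactly one of its halves. The resulting nested cells shrink to a point $s_F(z)\in F^{-1}(z)$. Set
\[
\nu_F=(s_F)_*\vol_\hyp.
\]
By stability of the degree, if such maps converge uniformly, $F_j\to F$, then $s_{F_j}\to s_F$ almost everywhere and $\nu_{F_j}\to\nu_F$ weakly.

If $F$ is piecewise smooth, the area formula gives $\nu_F=m_F^{n/(n-1)}dv_g$. Here $m_F(y)=|\det dF|^{(n-1)/n}$ if $s_F(F(y))=y$, and $m_F(y)=0$ otherwise. Where $m_F\ne0$, let $O_F=(dF\,dF^*)^{-1/2}dF$ be the orthogonal part of~$dF$. For $\varepsilon\in(0,1)$, set
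\[
\Sigma_F=m_FO_F+\varepsilon|dF|^{2n-2}dF.
\]

\begin{proof}[Proof of Theorem~\ref{theo:conf}]
\emph{Step 1: approximate solutions of $\dv\Sigma_F=0$.} Take shape-regular triangulations of~$M$ with mesh $\delta_j\to0$. Let $\mathcal V_j$ be the finite-dimensional space of vector fields $\sum_v\varphi_v\xi_v$, where $\varphi_v$ are the barycentric coordinates and $\xi_v$ is a vector at the vertex~$v$, extended by radial parallel transport. To $\xi\in\mathcal V_j$ associate the map $F=\exp^\hyp\xi$ and the linear form on~$\mathcal V_j$
\[
\mathcal A(\xi)\zeta=\int_M\big\langle\Sigma_F,\nabla(d\exp_\xi\zeta)\big\rangle\,dv_g.
\]
This form depends continuously on~$\xi$. Indeed, let $\xi'\to\xi$. For almost every~$y$ with $\det dF(y)\ne0$, we have $s_{F'}(F'(y))\to s_F(F(y))$, and the maps $F'$ are injective on a fixed neighborhood of~$y$. So the condition $s_{F'}(F'(y))=y$ is eventually equivalent to $s_F(F(y))=y$, and dominated convergence applies.

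Let $F_t=\exp(t\xi)$. In a parallel frame, $L=dF_t$ satisfies the Jacobi equation $L''=RL$ with $R\ge0$. Hence $|L|^{2n}$ is convex in~$t$. So is the sum $\|L\|_1$ of the singular values: if $O$ is orthogonal and $L(t_0)O^*\ge0$, then $\tr(LO^*)$ supports $\|L\|_1$ from below at~$t_0$, with second derivative $\tr(RLO^*)\ge0$ there. Comparing the derivatives at $t=1$ with the increments on $[0,1]$, and using $\int m_F^{n/(n-1)}=\vol(M,\hyp)$, we get
\[
\mathcal A(\xi)\xi\ \ge\ \frac\varepsilon{2n}\int_M|dF|^{2n}-C,
\]
with $C$ independent of $j$ and~$\varepsilon$.

A bound on $\int|dF|^{2n}$ controls the modulus of continuity of the equivariant lift~$\tilde F$. Then the generators of $\pi_1M$ move $\tilde F(y_0)$ by a bounded amount. This confines $\tilde F(y_0)$ to a compact set, as $\pi_1M$ fixes no point at infinity. So $\xi$ is bounded in~$W^{1,2n}$. Consequently $\mathcal A(\xi)\xi>0$ for large~$\xi$. By Brouwer's theorem, $\mathcal A$ has a zero~$\xi_j$, and the corresponding map satisfies $\varepsilon\int|dF_j|^{2n}\le C$. For fixed~$\varepsilon$, pass to a subsequence such that $F_j\to F$ uniformly, with $F\in W^{1,2n}$, and $m_{F_j}\to m_\varepsilon$ weakly in $L^{n/(n-1)}$.

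\emph{Step 2: testing against convex functions.} Let $f\ge0$ be smooth and compactly supported on~$\tilde M$, and let $\psi$ be smooth, convex and $1$-Lipschitz on~$\Hy^n$. The sum of the deck translates of $f\,\nabla\psi(\tilde F_j)$ is a vector field along~$F_j$. It has the form $d\exp_{\xi_j}\Theta(\xi_j)$, for a fixed smooth fiber-preserving map $\Theta$ of~$TM$. On each simplex, $|\nabla^2\xi_j|\le C(|\nabla\xi_j|+|\xi_j|)$ in supremum norm. So the $W^{1,2n}$ distance from $\Theta(\xi_j)$ to its interpolant in~$\mathcal V_j$ is $O(\delta_j(1+\|\nabla\xi_j\|_\infty))=O(\delta_j^{1/2})$. Therefore
\[
\int_{\tilde M}f\,\langle\Sigma_{F_j},A\,dF_j\rangle+\langle\Sigma_{F_j}\nabla f,\nabla\psi\rangle\longrightarrow0.
\]
We have $\langle dF,A\,dF\rangle\ge0$ and
\[
\langle O_F,A\,dF\rangle=\tr\big(A(dF\,dF^*)^{1/2}\big)\ge n(\det A)^{1/n}|\det dF|^{1/n}.
\]
Also $\varepsilon\int|dF_j|^{2n-1}\le C\varepsilon^{1/2n}$. In the limit,
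\[
\int_{\tilde M}f\cdot n(\det A)^{1/n}\circ\tilde F\ d\nu_F\ \le\ \int_{\tilde M}|\nabla f|\,m_\varepsilon\,dv_g+C_f\,\varepsilon^{1/2n},
\]
where $C_f$ does not depend on~$\psi$. The left side is at least the integral of $n(\det A)^{1/n}$ over the set $\tilde s_F^{-1}\{f>1\}\subseteq\Hy^n$, whose volume is $\nu_F\{f>1\}$. Exhaust this set by compact sets and apply Theorem~\ref{theo:small}. We may then replace the left side by $P_r(\nu_F\{f>1\})$.

Let $\varepsilon\to0$ and take weak limits $\nu$ and~$m$. For smooth~$f$, and hence for Lipschitz~$f$, we obtain
\begin{equation}\label{eq:weak}
P_r(\nu\{f>1\})\le\int_{\tilde M}|\nabla f|\,m\,dv_g,\qquad\int_Mm^{\frac n{n-1}}dv_g\le\vol(M,\hyp)=\nu(M).
\end{equation}

\emph{Step 3: identification of the limit.} Set $\lambda=m^{1/(n-1)}$. Radial cutoffs in~\eqref{eq:weak}, the Euclidean lower bound for~$P_r$ and H\"older's inequality give $\nu(B(x,s))\le C\int_{B(x,2s)}\lambda^n$ for small~$s$. So $\nu$ is absolutely continuous. At a Lebesgue point, use a linear cutoff between the radii $s$ and $(1+\eta)s$, and let $s\to0$, then $\eta\to0$. This gives $d\nu/dv_g\le\lambda^n$. By the second part of~\eqref{eq:weak}, $\nu=\lambda^ndv_g$.

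Finally, $W(s)=\int_{B(x,s)}m$ satisfies, for almost every small~$s$,
\[
W'\ge n\omega_n^{1/n}\Big(\int_{B(x,s)}\lambda^n\Big)^{1-1/n}\ge n\omega_n^{1/n}\vol(B(x,s))^{-1/n}\,W\ge\Big(\frac ns-C\Big)W.
\]
Thus $e^{Cs}s^{-n}W(s)$ is nondecreasing, and $m$ is bounded.
\end{proof}

\section{Isoperimetry and the volume of balls}\label{sec:balls}

In this section, we show that an isoperimetric inequality for $\lambda^2g$ forces some ball of~$g$ to be large. All distances and integrals refer to~$g$.

\begin{theorem}\label{theo:balls}
Let $(M,g)$ be a closed Riemannian $n$-manifold, with $n\ge3$, and let $r>0$. Suppose that a bounded function $\lambda\ge0$ on~$M$ satisfies~\eqref{eq:iso}. If $V_{\tilde M}(r)\le V(r)$, then
\[
\int_M\lambda^n\le\int_M\lambda^{n-2}.
\]
\end{theorem}

For $\lambda\equiv1$, one would integrate~\eqref{eq:iso} along concentric balls. In general, we shrink all the sets $\{y:d(x,y)<t(y)\}$ at once. The radius is allowed to depend on~$y$, and a density $p$ keeps track of the inverse of their volume.

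\begin{proof}
Fix small parameters $\theta\gg\eta\gg\varepsilon>0$ and a large number~$\Lambda$, chosen in this order. Constants $c,C$ depend only on $g,\lambda,r$.

\emph{Step 1: the flow.} Let $D(t)=\int_0^t\kappa$, which is comparable to~$t^2$ on $[0,r]$, and let $D_x=D(d(x,\cdot))$ for $x\in\tilde M$. Choose smooth nondecreasing functions $\phi,\chi:\R\to[0,1]$ such that
\begin{itemize}
\item $\phi=0$ on $(-\infty,0]$, $\phi=1$ on $[1,\infty)$, and $\phi'\ge\phi$ where $\phi\le1-\eta$;
\item $\chi=0$ on $(-\infty,2\varepsilon]$ and $\chi=1$ on $[3\varepsilon,\infty)$.
\end{itemize}
Given functions $\tau,p$ on~$M$, lifted to~$\tilde M$, define
\[
f_x=\phi\Big(\frac{\tau-D_x}\varepsilon\Big),\qquad f_x'=\frac1\varepsilon\,\phi'\Big(\frac{\tau-D_x}\varepsilon\Big),\qquad e(x)=\int_{\tilde M}f_x\,p.
\]
The function $e$ descends to~$M$. With $\langle\cdot\rangle$ denoting the mean over~$M$, put
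\[
\alpha=\frac1{\vol M}\Big(\frac{\exp(\Lambda e)}{\langle\exp(\Lambda e)\rangle}+\theta\Big),\qquad u=\int_{\tilde M}\alpha(x)f_x\,dx,\qquad u'=\int_{\tilde M}\alpha(x)f'_x\,dx.
\]
Consider the ordinary differential equation in $C(M)^2$
\[
\dot\tau=-\chi(\tau)\,u,\qquad\dot p=\chi(\tau)\,u'p,\qquad\tau(0)=D(r),\qquad p(0)=\frac{1-3\theta}{V(r)}.
\]
Since $\int_M\alpha=1+\theta$, the functions $u,u'$ are bounded and the solution exists for all positive times. It satisfies $2\varepsilon\le\tau\le D(r)$, and $p$ is nondecreasing.

By dominated convergence, $u$ is a $C^1$ function of $(y,\tau)$ for given~$\alpha$. So $\tau$ is~$C^1$, and $\xi=\nabla\tau$ satisfies
\begin{equation}\label{eq:xi}
\dot\xi=-\chi\int_{\tilde M}\alpha\,\nabla f_x\,dx-\chi'u\,\xi,\qquad\nabla f_x=f_x'\,(\xi-\nabla D_x).
\end{equation}
Define $t\in(0,r]$ by $\tau=D(t)$. Then $|\nabla D_x|\le\kappa(t)$ on the support of~$f_x$. Hence $|\xi|\le\kappa(r)$ at all times.

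We shall exchange $\int_Mdx\int_{\tilde M}dy$ and $\int_Mdy\int_{\tilde M}dx$ for deck-invariant integrands. In particular, the derivative of $\Psi=\Lambda^{-1}\log\langle\exp(\Lambda e)\rangle+\theta\langle e\rangle$ is $\int_M(u\dot p+u'p\dot\tau)=0$. The hypothesis on balls gives $e\le1-3\theta$ at time zero, so $\langle e\rangle\le\Psi\le1-2\theta$ at all times. Since $f_x=1$ where $D_x\le\tau/2$, we have $\int f_x\,dx\ge c\tau^{n/2}$. Therefore
\begin{equation}\label{eq:mass}
\int_M\tau^{n/2}p\le C,\qquad u\ge c\,\theta\tau^{n/2}.
\end{equation}
The first bound makes $e$ Lipschitz, uniformly in time and in~$\Lambda$. For large~$\Lambda$, the bound on~$\Psi$ thus gives $e\le1-\theta$ everywhere. By the second bound, there is a time $\mathsf T$, independent of $\eta,\varepsilon,\Lambda$, at which $\tau\le\theta$. At that time, H\"older's inequality gives
\begin{equation}\label{eq:end}
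\int_M\tau\,p^{1/n}\le C\sqrt\theta.
\end{equation}

\emph{Step 2: a Lyapunov function.} Set $k(s)=\kappa(s)$ for $s\le r$, and $k(s)=\kappa(r)(V(s)/V(r))^{1/n}$ for $s\ge r$. The function $\pi(s)=P_r(V(s))/V(s)$ equals $1/\kappa$ on $(0,r]$, and
\[
\pi'(s)=-\frac{\kappa'(\min\{s,r\})}{k(s)\kappa(s)}.
\]
Where $\lambda>0$, define $\rho$ by $V(\rho)=\lambda^n/p$, put $K=k(\rho)/\lambda$, and set
\[
\LL=\frac1{2\lambda}\int_0^\rho\frac k\kappa\,ds+\frac\lambda2\Big(\kappa(t)^2\int_t^\rho\frac{ds}{k\kappa}-t\Big)+\frac{|\xi|^2}{2K}.
\]
Regard $\LL$ as a function of $(\tau,p,\xi)$. We have $-p\,\partial_p=\kappa(\rho)\partial_\rho$ and $\kappa k'/k\le1$, and $\kappa'$ is decreasing. Hence
\[
-p\,\partial_p\LL\ge\frac K2+\frac{\kappa(t)^2-|\xi|^2}{2K},\qquad
\partial_\tau\LL=\lambda\Big(\kappa'(t)\int_t^\rho\frac{ds}{k\kappa}-\pi(t)\Big)\ge-\lambda\pi(\rho).
\]
On the support of~$f_x$,
\[
\frac K2+\frac{\kappa(t)^2-|\xi|^2}{2K}+\frac{\xi\cdot(\xi-\nabla D_x)}K\ge\frac K2+\frac{|\xi-\nabla D_x|^2}{2K}\ge|\xi-\nabla D_x|.
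\]
Together with~\eqref{eq:xi}, these inequalities give
\begin{equation}\label{eq:lyap}
\dot\LL\le\chi\int_{\tilde M}\alpha(x)\big(\lambda\pi(\rho)f_x-|\nabla f_x|\big)\,dx.
\end{equation}

\emph{Step 3: use of the isoperimetric inequality.} Let $U_x=\{f_x>1-\eta\}$. Then $\int_{U_x}p\le e(x)/(1-\eta)\le1$. By concavity of~$P_r$ and~\eqref{eq:iso},
\[
\int_{U_x}\lambda^n\pi(\rho)=\int_{U_x}p\,P_r(\lambda^n/p)\le P_r\Big(\int_{U_x}\lambda^n\Big)\le\int_{\tilde M}\lambda^{n-1}|\nabla f_x|+C\eta.
\]
Next, $f_x\le\mathbf 1_{U_x}+\varepsilon f_x'$. As $\rho$ is bounded, $\lambda\pi(\rho)\le Cp^{1/n}$. The function $(1-\chi)|\nabla f_x|$ is at most $C_\eta/\varepsilon$ and is supported in $B(x,C\sqrt\varepsilon)$. Multiplying~\eqref{eq:lyap} by $\lambda^{n-1}$ and integrating, we obtain
\[
\Big[\int_M\lambda^{n-1}\LL\Big]_0^{\mathsf T}\le\mathsf T\big(C\eta+C_\eta\varepsilon^{\frac n2-1}\big)+C\varepsilon\int_0^{\mathsf T}\!\!\int_M\chi u'p^{1/n}.
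\]
The last term is at most $C\varepsilon\int_Mp(\mathsf T)^{1/n}\le C\sqrt\theta$, by~\eqref{eq:end}. Moreover, $\LL\ge-C\sqrt\tau-C\tau p^{1/n}$, so $\int_M\lambda^{n-1}\LL\ge-C\sqrt\theta$ at time~$\mathsf T$. Let $\varepsilon$, $\eta$ and $\theta$ tend to zero, in this order. We find
\begin{equation}\label{eq:positive}
\int_M\lambda^{n-1}\LL_0\ge0,
\end{equation}
where $\LL_0$ is the value of~$\LL$ for $t=r$, $\xi=0$ and $V(\rho)=\lambda^nV(r)$.

\emph{Step 4: the initial value.} With the variable $v=(V(s)/V(r))^{1/n}$,
\[
2\LL_0=r\Big(\frac1\lambda-\lambda\Big)+n\int_1^\lambda\Big(\frac k\lambda+\frac{\lambda\kappa(r)^2}k\Big)\frac{dv}v.
\]
If $\lambda\ge1$, then $k=\kappa(r)v$ and the integral equals $\kappa(r)(\lambda-1/\lambda)$. If $\lambda<1$, Lemma~\ref{lem:kappa} gives $k\ge\kappa(r)v\ge\kappa(r)\lambda$ on $[\lambda,1]$. The integrand increases with~$k$ in this range, so the oriented integral is at most the same expression. In both cases,
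\[
2\LL_0\le\big(r-n\kappa(r)\big)\Big(\frac1\lambda-\lambda\Big).
\]
Since $n\kappa(r)<r$, the result follows from~\eqref{eq:positive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose that $V_{\tilde M}(r)\le V(r)$ for some $r<r_n$, and take $\lambda$ from Theorem~\ref{theo:conf}. By Theorem~\ref{theo:balls} and H\"older's inequality,
\[
\vol(M,\hyp)=\int_M\lambda^n\le\int_M\lambda^{n-2}\le\vol(M,\hyp)^{1-\frac2n}\vol(M,g)^{\frac2n}.
\]
Hence $\vol(M,g)\ge\vol(M,\hyp)$.
\end{proof}

We end with the infinitesimal limit of the theorem and its combination with Theorem~\ref{theo:zhang}.

\begin{corollary}\label{coro}
Let $g$ be a metric on a closed hyperbolic $n$-manifold, with $n\ge3$.
\begin{enumerate}
\item If $\scal(g)\ge-n(n-1)$, then $\vol(M,g)\ge\vol(M,\hyp)$.
\item There is $\delta_n'>0$ such that $\vol(M,g)<\delta_n'\vol(M,\hyp)$ implies $V_{\tilde M}(r)>V(r)$ for all $r>0$.
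\end{enumerate}
\end{corollary}

\begin{proof}
For~(1), the expansion~\eqref{eq:scal} shows that $(1+\varepsilon)g$ satisfies $V_{\tilde M}(r)\le V(r)$ for small~$r$. Apply Theorem~\ref{theo:main} and let $\varepsilon\to0$.

For~(2), we may assume that $M$ is oriented. Fix $0<s<\min\{1,r_n\}$ and put $\delta'_n=\min\{1,s^n\delta_n\}$. Theorem~\ref{theo:main} covers $r\le s$. For $r\ge s$, Theorem~\ref{theo:zhang} applied to $s^{-2}g$ gives $V_{\tilde M}(r)\ge s^nV(r/s)>V(r)$.
\end{proof}

\begin{remark}\label{rem:open}
Sections \ref{sec:conf} and~\ref{sec:balls} use the condition $r<r_n$ only through the bound $\PP(E)\ge P_r(|E|)$. Thus Conjecture~\ref{conj} holds in every dimension in which $\PP(E)\ge P(|E|)$ for all compact sets $E\subseteq\Hy^n$. We have not proved this inequality for large sets when $n\ge5$. In those dimensions, the analogue of~\eqref{eq:degree} contains a positive multiple of $\sigma_{n-4}(A)$, which cannot be bounded above in terms of $\det A$.
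\end{remark}

\end{document}
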